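\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mc}{\mathcal}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dfc}{\operatorname{def}}

\title[Special cycles in higher signature]{Special cycles in higher signature: \\ rigidity and limits of effective cycles}
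\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact unitary Shimura variety of signature $(p,q)$ with $p,q \geq 2$. We show that one Chern number detects Kudla's special cycles among all subvarieties of $X$, and even among all weak limits of effective cycles. In codimension $mq$, with $m<p$ and $2m<p+q$, the limits on which this number vanishes are exactly the positive combinations of special cycles of all co-ranks. It follows that special cycles do not deform and admit no Borcherds products, and that in codimension $q$ they generate a rational polyhedral face of the pseudo-effective cone.

As an application, we construct algebraic classes on smooth projective fourfolds which are represented by smooth, strictly strongly positive forms but are not pseudo-effective. The proof of the main theorem uses Bogomolov's inequality to produce an invariant measure, which is then classified by Ratner's theorem.
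\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kudla's program predicts that special cycles on a unitary Shimura variety satisfy the same linear relations as the Fourier coefficients of modular forms. Most of what is known beyond cohomology concerns signature $(n-1,1)$. Here we study the signatures $(p,q)$ with $p,q\geq 2$, where the cycles behave very differently.

\subsection{Special cycles}\label{ssec:intro:cycles}
Let $F/F_0$ be a CM extension with $F_0 \neq \Q$, and fix an embedding $F \to \C$. Let $V$ be an $F/F_0$ Hermitian space of dimension $n = p+q$, of signature $(p,q)$ at this embedding and positive definite at the other real places of $F_0$. We assume $p,q \geq 2$ throughout. Let $\mc{D}$ be the space of negative definite $q$-planes in $V_\C = V \otimes_F \C$. For a neat congruence subgroup $\Gamma \subseteq \SU(V)(F_0)$, the quotient
\[
X = \Gamma \backslash \mc{D}
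\]
is a smooth projective variety of dimension $pq$. The flat bundle with fiber $V_\C$ has a tautological subbundle $\mc{E}$ of rank $q$, with quotient $\mc{Q}$ of rank $p$. Both carry natural metrics, indicated by a hat.

For a positive definite subspace $U \subseteq V_\C$ with $0 \leq \dim U < p$, set $\mc{D}(U) = \{z \in \mc{D} : z \perp U\}$. We call $U$ \emph{periodic} if its stabilizer $\Gamma_U$ acts cocompactly on $\mc{D}(U)$. The image of $\mc{D}(U)$ is then a subvariety $Z(U) \subseteq X$ of codimension $q \dim U$. Subspaces defined over $F$ are periodic, and the resulting $Z(U)$ are the \emph{special cycles}. If $2 \dim U < n$, there are no other periodic subspaces (Lemma \ref{lem:periodic}).

To a positive semi-definite $m \times m$ Hermitian matrix $T$ of rank $r$, Kudla attaches a finite sum of classes
\begin{equation}\label{eq:corank}
c_q(\mc{E}^\vee)^{m-r} \cdot Z(U), \qquad \dim U = r.
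\end{equation}
Their generating series is modular in cohomology \cite{KM90}. The arithmetic Siegel--Weil formula concerns arithmetic volumes of these classes. For $q = 1$ and co-rank $m - r = 1$, Chen \cite{Che24} proved its Archimedean part in top degree by a limiting argument, in which the Chern form factor appears as one vector tends to zero. The larger aim is a modular generating series in (arithmetic) Chow groups. For $q = 1$, modularity in Chow groups is known \cite{Liu11,Rau26}. In codimension one it says that there are many meromorphic modular forms with special divisor, such as Borcherds products \cite{Bor99}. For general $(p,q)$ it is open; see \cite[\S 2.2]{GT26}.

We do not prove this modularity conjecture, nor any new case of the arithmetic Siegel--Weil formula. We answer a complementary question on the complex fiber: which effective cycles, and which limits of effective cycles, have the same cohomology classes as special cycles?

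\subsection{Results}
Fix $1 \leq m < p$, and set $k = p-m$ and $d = kq$. Cycles of codimension $mq$ have dimension $d$, and $d \geq k+1$ because $q \geq 2$. Define the \emph{defect} of $\alpha \in H^{2mq}(X,\R)$ by
\begin{equation}\label{eq:defect}
\dfc(\alpha) = \int_X \alpha \cdot c_{k+1}(\mc{Q}^\vee) \cdot c_1(\mc{E})^{d-k-1}.
\end{equation}

\begin{theoremA}
Let $S$ be a current on $X$ which is a weak limit of effective $\R$-cycles of codimension $mq$. Then $\dfc(S) \geq 0$, with equality if and only if
\begin{equation}\label{eq:main}
S = \sum_{U} a_U \, c_q(\widehat{\mc{E}})^{m - \dim U} \wedge \delta_{Z(U)}, \qquad a_U \geq 0.
\end{equation}
The sum runs over $\Gamma$-orbits of periodic subspaces with $\dim U \leq m$, and converges in mass.
\end{theoremA}

This is Theorem \ref{thm:main} below. Up to sign, the terms in \eqref{eq:main} are the currents representing \eqref{eq:corank}, in every co-rank. For $2m<n$ we deduce the following (Corollaries \ref{cor:rigid} and \ref{cor:polyhedral}).
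\begin{enumerate}
\item A subvariety of codimension $mq$ is special if and only if its defect is zero. An effective cycle numerically equivalent to a combination of special cycles is itself special.
\item No effective sum of special cycles deforms. On no subvariety of dimension $d+1$ is there a nonconstant function whose poles all lie on special cycles. Thus the relations predicted by Kudla cannot arise as they do for $q = 1$.
\item In codimension $q$, the special cycles generate a face of the pseudo-effective cone, and finitely many of them suffice.
\end{enumerate}

Theorem A concerns limits of cycles and is false for general positive currents. The difference is visible in cohomology. Call a class \emph{pseudo-effective} if it is a limit in $H^*(X,\R)$ of classes of effective $\R$-cycles. Call a form \emph{strictly strongly positive} if it lies in the interior of the cone of strongly positive forms at every point.

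\begin{theoremB}
For every $V$ as above, there are neat congruence subgroups $\Gamma$ such that $X$ carries a $\Q$-cycle of codimension $q$ whose class is represented by a smooth, closed, strictly strongly positive form, and is not pseudo-effective.
\end{theoremB}

This is Theorem \ref{thm:positive} below. For $p = q = 2$, the variety $X$ is a fourfold. Demailly \cite{Dem82} asked whether every closed strongly positive current whose class lies in the real span of the Hodge classes is a weak limit of effective cycles. Babaee and Huh \cite{BH17} gave a counterexample. Their current is singular, and their obstruction is attached to the current itself. In Theorem B the current is smooth, its class is algebraic, and \emph{no} current in that class is a limit of effective cycles. See \cite{DELV11} for a comparison of the pseudo-effective and strongly positive cones on abelian varieties.

\subsection{Strategy and related work}
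Linear algebra shows that a current of defect zero has the same kind of tangent planes as a special cycle. For a single subvariety, one could then apply the local rigidity theorems for sub-Grassmannians of Walters, Bryant and Hong (see \cite{Bry00,Hon07}). Thus (1) is close to known results. Limits are harder, because the approximating subvarieties may have unbounded curvature and topology, so that their Gauss maps have no useful limit.

We replace the Gauss map by a destabilizing subsheaf. After slicing down to dimension $q$, the second Chern number of $\mc{Q}^\vee$ on the approximating cycles tends to zero. Bogomolov's inequality then gives a line subsheaf carrying almost all of $c_1(\mc{Q}^\vee)$. This lifts the cycles to a flag bundle with bounded mass. The limit of the lifts is a foliation cycle in the sense of Sullivan \cite{Sul76}, which amounts to an $\SU(1,q)$-invariant measure, and Ratner's theorem applies.

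Ratner's theorem has been applied before to limits of cycles already known to be homogeneous, for example in \cite{CU05,TT23}. The polyhedrality in (3) follows the pattern of Bruinier and M\"oller \cite{BM19} for the cone of Heegner divisors. Theorem B uses a random harmonic form, with sup-norm estimates in the style of Salem and Zygmund \cite{SZ54}.

\section{Hermitian symmetric domain}

\subsection{Setup}\label{ssec:setup}
Set $G = \SU(V_\C)$, and $G_U = \SU(U^\perp) \subseteq G$ for $U$ as above. The group $G_U$ acts transitively on $\mc{D}(U)$. At a point $z \in \mc{D}$, write $E = z$ and $Q = z^\perp$ for the fibers of $\mc{E}$ and $\mc{Q}$, with the positive definite metrics $-(\,,)$ and $(\,,)$. The tangent space is $\Hom(E,Q)$. We use $\doteq$ for equality up to a positive constant.

For a unit vector $e \in E$ and a subspace $P \subseteq Q$, let $\omega_e$ and $\omega_P$ be the $(1,1)$-forms on $\Hom(E,Q)$ given by the Hermitian forms $|ue|^2$ and $|\mathrm{pr}_P \circ u|^2$. We normalize so that
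\[
\omega := \omega_Q = c_1(\widehat{\mc{E}}) = c_1(\widehat{\mc{Q}}^\vee)
\]
is the K\"ahler form, which we use to measure degrees. The curvature of $\widehat{\mc{E}}$ along $e$ is $\omega_e$, and that of $\widehat{\mc{Q}}$ along a unit vector $x$ is $-\omega_{\C x}$. In particular $\mc{E}$ and $\mc{Q}^\vee$ are nef.

Set $\phi_P = \omega_P^{q \dim P}$. This is a decomposable positive form with kernel $\Hom(E, Q \cap P^\perp)$. Hence
\begin{equation}\label{eq:phi}
*\phi_P \doteq \phi_{Q \cap P^\perp}, \qquad
\phi_P \wedge \phi_{P'} \doteq
\begin{cases} \phi_{P+P'} & \text{if } P \cap P' = 0, \\ 0 & \text{otherwise.} \end{cases}
\end{equation}
Let $\mc{W}_m$ be the bundle of real $(mq,mq)$-forms spanned at each point by the $\phi_U$ with $U \subseteq Q$ of dimension $m$. Let $\mc{C}_m \subseteq \mc{W}_m$ be the convex cone they generate. Both are $G$-invariant.

\subsection{Chern forms}\label{ssec:chern}
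Let $\pi_j \colon \Gr_j \to X$ be the bundle of $j$-dimensional subspaces $P$ of $\mc{Q}$. Let $\eta_j$ be the Chern form of the dual determinant of its tautological subbundle. Split the tangent bundle of $\Gr_j$ using the Chern connection of $\widehat{\mc{Q}}$. By the curvature formula for a subbundle, $\eta_j$ at $(z,P)$ is the sum of the vertical Fubini--Study form and the horizontal form $\omega_P$. Thus $\eta_j$ is semipositive of rank $j(n-j)$, the form $\omega + \eta_j$ is K\"ahler, and
\begin{equation}\label{eq:etatop}
\eta_j^{j(n-j)} \doteq \phi_P \wedge \vol_{\mathrm{fiber}}.
\end{equation}
The kernel of $\eta_j$ is the horizontal lift of $\Hom(E, Q \cap P^\perp)$. This is the tangent space of $\{(z',P) : z' \in \mc{D}(P)\}$.

We have $c(\mc{E})c(\mc{Q}) = 1$ in real cohomology, so the Chern classes of each bundle are the Segre classes of the other. Compute these by fiber integration on $\Gr_1$ and on the bundle of hyperplanes in $\mc{E}$. For $r\leq p$ we find
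\begin{equation}\label{eq:segre}
\gamma := c_q(\widehat{\mc{E}}) \doteq \int_{x \in Q,\, |x| = 1} \phi_{\C x} \, dx,
\qquad
c_r(\widehat{\mc{Q}}^\vee) \doteq \int_{e \in E,\, |e| = 1} \omega_e^r \, de.
\end{equation}
These are identities of forms, because both sides are $G$-invariant and hence harmonic.

\begin{lemma}\label{lem:linear}
Let $A \subseteq \Hom(E,Q)$ be a subspace of dimension $d = kq$. The restriction of $c_{k+1}(\widehat{\mc{Q}}^\vee) \wedge \omega^{d-k-1}$ to $A$ is non-negative. It vanishes if and only if $A = \Hom(E,Q')$ for a $k$-dimensional subspace $Q' \subseteq Q$.
\end{lemma}
\begin{proof}
The form $\omega_e|_A$ is semipositive of rank $\dim Ae$. By \eqref{eq:segre}, the restriction is non-negative, and it vanishes exactly when $\dim Ae \leq k$ for every $e$. This holds for $A = \Hom(E,Q')$.

Conversely, suppose it holds, and choose a basis $e_1, \ldots, e_q$ of $E$. The inclusion $A \subseteq \bigoplus_a e_a^* \otimes Ae_a$ is an equality by dimension, and each $Ae_a$ has dimension $k$. For $a \neq b$ we get $A(e_a + e_b) = Ae_a + Ae_b$, which forces $Ae_a = Ae_b$.
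\end{proof}

\subsection{Periodic subspaces}

\begin{lemma}\label{lem:periodic}
There are only countably many periodic subspaces. A positive definite subspace of dimension $<p$ defined over $F$ is periodic. A periodic subspace $U$ with $2 \dim U < n$ is defined over $F$.
\end{lemma}
\begin{proof}
Let $U$ be periodic. The group $\Gamma_U$ is finitely generated, and its image in $\mathrm{PU}(U^\perp)$ is a lattice. By Borel density it acts irreducibly on $U^\perp$, with unbounded image. So $U$ is the set of vectors with bounded $\Gamma_U$-orbit, which gives countability. If $U$ is defined over $F$, then $\SU(U^\perp)$ is anisotropic over $F_0$, and its arithmetic subgroups are cocompact.

Finally, suppose $U$ is periodic and $2 \dim U < n$. For $\sigma \in \mathrm{Aut}(\C/F)$, the subspace $\sigma(U^\perp)$ is $\Gamma_U$-stable and meets $U^\perp$ nontrivially. By irreducibility it equals $U^\perp$. Hence $U^\perp$ and $U$ are defined over $F$.
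\end{proof}

\begin{lemma}\label{lem:subgroups}
Let $U_0 \subseteq V_\C$ be positive definite of dimension $< p$, and let $L \subseteq G$ be a closed connected subgroup containing $G_{U_0}$. Then there is a subspace $U \subseteq U_0$ such that $L$ contains $G_U$ and preserves $U$.
\end{lemma}
\begin{proof}
Set $W = U_0^\perp$, so that
\[
\operatorname{Lie} G = \mathfrak{s}(\mathfrak{u}(W) \oplus \mathfrak{u}(U_0)) \oplus \Hom(W,U_0).
\]
As $\dim W \geq 3$, the real representation $W^*$ of $G_{U_0}$ is irreducible with endomorphism ring $\C$. The last summand is its isotypic component. Hence $\operatorname{Lie} L = \mathfrak{l}' \oplus \Hom(W,U_1)$, with $\mathfrak{l}'$ in the first summand and $U_1 \subseteq U_0$ a complex subspace. The algebra $\mathfrak{l}'$ normalizes $\Hom(W,U_1)$, so it preserves $U_1$. Also $\mathfrak{su}(W)$ and $\Hom(W,U_1)$ generate $\mathfrak{su}(W \oplus U_1)$. Take $U = (W \oplus U_1)^\perp$.
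\end{proof}

For $U$ periodic, define
\[
\mc{D}^\circ(U) = \mc{D}(U) \setminus \bigcup_{U' \text{ periodic},\ U' \not\subseteq U} \mc{D}(U').
\]
These Borel sets are pairwise disjoint. We have removed countably many proper analytic subsets, so $\mc{D}^\circ(U)$ has full measure in $\mc{D}(U)$.

\subsection{Limits of effective cycles}
For a projective manifold $M$, let $\mc{P}_r(M)$ be the weak closure of the set of effective $\R$-cycles of dimension $r$, viewed as currents. It is a closed convex cone. Its subsets of bounded mass are relatively compact and metrizable. So each of its elements is the limit of a sequence of cycles, and every pseudo-effective class is represented in $\mc{P}_r(M)$.

A current of order zero can be written as $\tau \sigma$, with $\sigma$ a positive measure and $\tau$ a Borel field of forms. Elements of $\mc{P}_r(M)$ are closed and strongly positive. For these, $\tau$ is $\sigma$-almost everywhere a finite sum of decomposable positive forms. The kernels of the summands in any such expression are $r$-planes, which we call \emph{tangent planes} of the current. If a smooth form is non-negative on all $r$-planes and pairs to zero with the current, then it vanishes on all tangent planes at almost every point.

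\begin{lemma}\label{lem:crofton}
If $\eta$ is the Chern form of a Hermitian line bundle on $M$ and is semipositive, then $\eta \wedge \mc{P}_r(M) \subseteq \mc{P}_{r-1}(M)$.
\end{lemma}
\begin{proof}
Add to $\eta$ a small rational multiple of an integral K\"ahler form and apply Tian's theorem \cite{Tia90}. This shows that $\eta$ is a uniform limit of positive multiples of Fubini--Study forms $\omega_{\mathrm{FS}}$ for projective embeddings of $M$. For a subvariety $Y$, Crofton's formula expresses $\omega_{\mathrm{FS}} \wedge \delta_Y$ as the average of the hyperplane sections of $Y$. The lemma follows because $\mc{P}_{r-1}(M)$ is a closed convex cone.
\end{proof}

\section{Main theorem}

\subsection{Statement of main theorem}

\begin{theorem}\label{thm:main}
Every $S \in \mc{P}_d(X)$ has $\dfc(S) \geq 0$. Equality holds if and only if
\[
S = \sum_U a_U \, \gamma^{m - \dim U} \wedge \delta_{Z(U)}
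\]
for some $a_U \geq 0$, where $U$ runs over $\Gamma$-orbits of periodic subspaces of dimension at most $m$, and the sum converges in mass.
\end{theorem}

Every such sum does lie in $\mc{P}_d(X)$, by Lemma \ref{lem:crofton} and the identity $\gamma \doteq \pi_{1*} \eta_1^{n-1}$. We deduce the theorem from the following invariance statement, whose proof occupies Sections \ref{ssec:bogomolov}--\ref{ssec:measure}.

\begin{proposition}\label{prop:invariance}
Suppose $S \in \mc{P}_d(X)$ has $\dfc(S) = 0$, and let $\tilde S$ be its pullback to $\mc{D}$. Then $\tilde S = \sum_U 1_{\mc{D}^\circ(U)} \tilde S$, where $U$ runs over periodic subspaces, and each current $1_{\mc{D}^\circ(U)} \tilde S$ is $G_U$-invariant.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Proposition \ref{prop:invariance}]
Write $S = \tau \sigma$. By Lemma \ref{lem:linear} we have $\dfc(S) \geq 0$, and
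\begin{equation}\label{eq:cone}
\dfc(S) = 0 \iff \tau \in \mc{C}_m \text{ almost everywhere.}
\end{equation}
By \eqref{eq:phi} and \eqref{eq:segre}, each $\gamma^{m - \dim U} \wedge \delta_{Z(U)}$ is nonzero and takes values in $\mc{C}_m$. This proves one direction.

Suppose $\dfc(S) = 0$, and set $S_U = 1_{\mc{D}^\circ(U)} \tilde S$. The current $1_{\mc{D}(U)} \tilde S$ is closed by the Skoda--El Mir theorem, so it is the direct image of a current on the submanifold $\mc{D}(U)$; see \cite[III.2]{Dem12}. Hence the tangent planes of $S_U$ are tangent to $\mc{D}(U)$. That is, $S_U$ takes values in the cone generated by the $\phi_{U'}$ with $U \subseteq U' \subseteq Q$ and $\dim U' = m$. In particular $S_U = 0$ if $\dim U > m$.

Since $S_U$ is $G_U$-invariant, it is an invariant field of forms times the invariant measure on $\mc{D}(U)$. The stabilizer of $z$ in $G_U$ acts transitively on the subspaces $U'$ above. So the invariant elements of our cone form a single ray, spanned by the average of the $\phi_{U'}$. The current $\gamma^{m - \dim U} \wedge \delta_{\mc{D}(U)}$ has the same properties as $S_U$, so $S_U$ is a non-negative multiple of it. The multiple depends only on the $\Gamma$-orbit of $U$, and we sum over $U$.
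\end{proof}

\subsection{Bogomolov instability}\label{ssec:bogomolov}

\begin{lemma}\label{lem:bogomolov}
Let $Y$ be a smooth projective variety of dimension $q \geq 2$, and let $\mc{F}$ be a nef vector bundle on $Y$. Set $\omega = c_1(\mc{F})$. Assume $\omega^q > 0$ and
\[
c_2(\mc{F}) \cdot \omega^{q-2} \leq \delta \, \omega^q \quad \text{for some } 0 < \delta < 1/4.
\]
Then $\mc{F}$ has a saturated subsheaf $\mc{L}$ of rank one with $c_1(\mc{F}/\mc{L}) \cdot \omega^{q-1} \leq 3 \delta \, \omega^q$.
\end{lemma}
\begin{proof}
Let $h = \omega + \epsilon H$, with $H$ ample and $\epsilon > 0$ small and rational. If $\mc{G}$ is a torsion-free quotient of $\mc{F}$, then $c_1(\mc{G})$ has non-negative intersection with any $q-1$ nef classes. For ample classes this follows by restricting to a general complete intersection curve, and in general by continuity.

Let $\mc{G}_1, \mc{G}_2, \ldots$ be the Harder--Narasimhan factors of $\mc{F}$ with respect to $h$, in order of decreasing slope. Let $r_i$ be their ranks and $d_i = c_1(\mc{G}_i) h^{q-1}$ their degrees. The last factor is a quotient of $\mc{F}$, so all $d_i \geq 0$. Also $\sum d_i = \omega h^{q-1} \leq h^q$. Bogomolov's inequality for semistable sheaves \cite[Theorem 7.3.1]{HL10} and the Hodge index theorem give
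\[
2\, \mathrm{ch}_2(\mc{G}_i) h^{q-2} \leq \frac{c_1(\mc{G}_i)^2 h^{q-2}}{r_i} \leq \frac{d_i^2}{r_i h^q}.
\]
Summing over $i$, we obtain
\[
(1 - 2\delta) \omega^q + O(\epsilon) \leq (\omega^2 - 2c_2(\mc{F})) h^{q-2} \leq \frac{d_1}{r_1} \cdot \frac{\sum d_i}{h^q} \leq \frac{d_1}{r_1}.
\]
Since $d_1 \leq \omega^q + O(\epsilon)$ and $1 - 2\delta > 1/2$, we have $r_1 = 1$ for small $\epsilon$. With $\mc{L} = \mc{G}_1$, we then have
\[
c_1(\mc{F}/\mc{L}) \omega^{q-1} \leq c_1(\mc{F}/\mc{L}) h^{q-1} = \omega h^{q-1} - d_1 \leq 2 \delta \omega^q + O(\epsilon). \qedhere
\]
\end{proof}

\subsection{Slicing and lifting}\label{ssec:lifting}
Fix $S$ as in Proposition \ref{prop:invariance}, and set $j = k-1$. (If $k = 1$, then $\Gr_0 = X$ and $\eta_0 = 0$.) For a current $S'$ of order zero, define a current on $\Gr_j$ by
\[
\Phi(S') = \pi_j^* S' \wedge \eta_j^{j(n-j)}.
\]
We use the same notation over $\mc{D}$. There $\Phi$ is $G$-equivariant, and it commutes with multiplication by bounded Borel functions on $\mc{D}$. By \eqref{eq:etatop},
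\begin{equation}\label{eq:Phi}
\Phi(\tau \sigma) \doteq (\tau \wedge \phi_P \wedge \vol_{\mathrm{fiber}}) \, (\sigma \otimes dP),
\end{equation}
where $dP$ is the invariant measure on the fibers of $\pi_j$.

\begin{lemma}\label{lem:injective}
The map $\Phi$ is injective on currents of order zero with values in $\mc{W}_m$.
\end{lemma}
\begin{proof}
Suppose $\Phi(\tau \sigma) = 0$. At almost every $z$, we have $\tau \wedge \phi_P = 0$ for almost all $P$ of dimension $k-1$, hence for all such $P$. By \eqref{eq:phi}, we get $\tau \wedge \phi_{P'} = 0$ for all $P'$ of dimension $k$. So $\tau \wedge *\phi_U = 0$ for all $U$ of dimension $m$. Thus $\tau \in \mc{W}_m$ is orthogonal to $\mc{W}_m$.
\end{proof}

Set $R = \Phi(S)$. Lemma \ref{lem:crofton} shows $R \in \mc{P}_q(\Gr_j)$. We claim that
\begin{equation}\label{eq:R}
R \wedge \eta_j = 0 \qquad \text{and} \qquad R \wedge c_2(\widehat{\mc{Q}}^\vee) = 0.
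\end{equation}
The first identity holds because $\eta_j$ has rank $j(n-j)$. For the second, \eqref{eq:cone} and \eqref{eq:phi} show that $\tau \wedge \phi_P$ is a combination of forms $\phi_U$ with $\dim U = p-1$. Each $\omega_e$ has rank one on the kernel of such a form, so \eqref{eq:segre} gives the claim.

Now let $M = \Gr_j \times_X \Gr_{p-1}$, with points written $(z,P,U)$, and set $\eta = \eta_j + \eta_{p-1}$. The form $\omega + \eta$ is K\"ahler on $M$.

\begin{lemma}\label{lem:lift}
There is a current $R^\sharp \in \mc{P}_q(M)$ whose direct image on $\Gr_j$ is $R$, and which satisfies $R^\sharp \wedge \eta \wedge (\omega + \eta)^{q-1} = 0$.
\end{lemma}
\begin{proof}
Write $R$ as a limit of effective cycles $R_\nu$, and put $h = \omega + \eta_j$. For an effective $q$-cycle $Y$ on $\Gr_j$, set
\[
v(Y) = h^q \cdot Y, \qquad b(Y) = \bigl(c_2(\mc{Q}^\vee) \omega^{q-2} + \eta_j h^{q-1}\bigr) \cdot Y.
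\]
Both terms in $b(Y)$ are non-negative, and $b(R_\nu) \to 0$ by \eqref{eq:R}. Choose $\epsilon_\nu > 0$ with $\epsilon_\nu \to 0$ and $b(R_\nu)/\epsilon_\nu \to 0$. The components $Y$ of $R_\nu$ with $b(Y) > \epsilon_\nu v(Y)$ have total mass tending to zero, so we discard them.

Let $Y$ be a remaining component, with $\nu$ large. On $Y$ we have $h^q - \omega^q \leq q \eta_j h^{q-1}$, so $\omega^q \geq v(Y)/2$. Hence
\[
c_2(\mc{Q}^\vee) \omega^{q-2} \leq 2 \epsilon_\nu \omega^q, \qquad \eta_j \omega^{q-1} \leq 2 \epsilon_\nu \omega^q \qquad \text{on } Y.
\]
Apply Lemma \ref{lem:bogomolov} to $\mc{Q}^\vee$ on a resolution of $Y$. The resulting $\mc{L}$ is a subbundle outside codimension two, and its annihilator is a hyperplane in $\mc{Q}$. This gives a rational section of $M \to \Gr_j$ over $Y$. Let $Y^\sharp \subseteq M$ be the closure of its image. The projection formula gives
\[
\eta_{p-1} \omega^{q-1} \cdot Y^\sharp = c_1(\mc{Q}^\vee/\mc{L}) \omega^{q-1} \leq 6 \epsilon_\nu \, \omega^q \cdot Y.
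\]
So $\eta \omega^{q-1} \leq 8 \epsilon_\nu \omega^q$ on $Y^\sharp$. The classes $\eta$ and $\omega$ are nef, and the Khovanskii--Teissier inequalities \cite[\S 1.6]{Laz04} yield
\[
\eta^i \omega^{q-i} \cdot Y^\sharp \leq (8 \epsilon_\nu)^i \, \omega^q \cdot Y \qquad (0 \leq i \leq q).
\]

Replace each component $Y$ of $R_\nu$ by $Y^\sharp$. The resulting cycles on $M$ have bounded mass, and their pairing with $\eta \wedge (\omega + \eta)^{q-1}$ tends to zero. Let $R^\sharp$ be the limit of a subsequence.
\end{proof}

\subsection{The invariant measure}\label{ssec:measure}
By Lemma \ref{lem:lift}, the tangent planes of $R^\sharp$ lie in the kernel of $\eta$. At $(z,P,U)$, this kernel is the horizontal lift of $\Hom(E, Q \cap (P+U)^\perp)$. It has dimension $q$ if $P \subseteq U$, and is zero otherwise. Hence $R^\sharp$ is carried by the flag bundle $M_0 = \{P \subseteq U\}$. Moreover it is tangent to the foliation of $M_0$ whose leaves are the images of the sets $\{(z,P,U) : z \in \mc{D}(U)\}$, for fixed $P \subseteq U \subseteq V_\C$. So there is a finite positive measure $\mu_0$ on $M_0$ with
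\begin{equation}\label{eq:foliation}
\langle R^\sharp, \psi \rangle = \int_{M_0} \frac{\psi|_{\mathrm{leaf}}}{\vol_{\mathrm{leaf}}} \, d\mu_0
\end{equation}
for every $2q$-form $\psi$ on $M$.

Fix a base point $(z_0,P_0,U_0)$ over $\mc{D}$, with compact stabilizer $K_0 \subseteq G$. Then $M_0 = \Gamma \backslash G / K_0$. The leaves are the images of the orbits of $H = G_{U_0} \cong \SU(1,q)$. Let $\mu$ be the right $K_0$-invariant lift of $\mu_0$ to $\Gamma \backslash G$.

\begin{lemma}\label{lem:invariant}
The measure $\mu$ is right $H$-invariant.
\end{lemma}
\begin{proof}
Let $\mathfrak{p} \subseteq \operatorname{Lie} H$ be the noncompact part of the Cartan decomposition at $z_0$. It is stable under $K_0$. Let $(X_i)$ be an orthonormal basis of $\mathfrak{p}$. A vector field on $M_0$ tangent to the leaves is a $K_0$-equivariant function $v = \sum v_i X_i \colon \Gamma \backslash G \to \mathfrak{p}$. Its leafwise divergence is $\sum X_i v_i$.

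Extend the leafwise form $\iota_v \vol_{\mathrm{leaf}}$ to a smooth form on $M$, and apply \eqref{eq:foliation} to its differential. Since $R^\sharp$ is closed, we get $\int \sum X_i v_i \, d\mu = 0$. Averaging over $K_0$ shows that this holds for all smooth functions $v_i$, equivariant or not. So $\mathfrak{p}$ annihilates $\mu$, and $\mathfrak{p}$ generates $\operatorname{Lie} H$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:invariance}]
The group $H$ is generated by unipotent one-parameter subgroups. Ratner's theorem \cite{Rat91} therefore says that each ergodic $H$-invariant probability measure on $\Gamma \backslash G$ is the $L$-invariant measure on a closed orbit $\Gamma g L$, for a closed connected subgroup $L \supseteq H$. Its lift to $G$ is a sum of Haar measures on cosets $g'L$ with $g' \in \Gamma g$.

By Lemma \ref{lem:subgroups}, there is a subspace $U \subseteq g'U_0$ such that $g'Lg'^{-1}$ contains $G_U$ and preserves $U$. The orbit $\Gamma g L$ is compact, so $U$ is periodic. The Haar measure on $g'L$ is left $G_U$-invariant, and the map $G \to \mc{D}$, $g \mapsto g z_0$, sends $g'L$ onto $\mc{D}(U)$. So this Haar measure is carried by the preimage of $\mc{D}^\circ(U)$.

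Thus the lift of each ergodic measure has two properties:
\begin{itemize}
\item it is carried by the union of the preimages of the disjoint sets $\mc{D}^\circ(U)$;
\item its restriction to the preimage of each $\mc{D}^\circ(U)$ is left $G_U$-invariant.
\end{itemize}
By ergodic decomposition, the lift of $\mu$ has the same properties.

Formula \eqref{eq:foliation} and direct image to $\Gr_j$ recover $\Phi(\tilde S)$ from the lift of $\mu$. Both operations are $G$-equivariant and commute with multiplication by functions on $\mc{D}$. Hence
\[
\Phi(\tilde S) = \sum_U \Phi(1_{\mc{D}^\circ(U)} \tilde S),
\]
and the term indexed by $U$ is $G_U$-invariant. Lemma \ref{lem:injective} now gives the proposition.
\end{proof}

\subsection{Consequences for special cycles}

\begin{corollary}\label{cor:rigid}
Assume $2m < n$.
\begin{enumerate}
\item An irreducible subvariety of codimension $mq$ is a special cycle if and only if its defect is zero. If an effective cycle is numerically equivalent to a real linear combination of classes \eqref{eq:corank}, then all its components are special.
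\item Every effective sum of special cycles of codimension $mq$ is an isolated point of the Chow variety.
\item Let $Y \subseteq X$ be irreducible of dimension $d+1$. A rational function on the normalization of $Y$ is constant if all its polar divisors map onto special cycles.
\end{enumerate}
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:main} to the current of integration. Only terms with $\dim U = m$ can occur, by the dimension of the support, and these are special by Lemma \ref{lem:periodic}. The defect is a numerical invariant which is non-negative on each component. This gives (1).

There are countably many special cycles, so (1) implies (2). In (3), the level sets of a nonconstant function would be effective cycles homologous to its polar cycle. By (1), the variety $Y$ would be covered by countably many special cycles of dimension $d$, which is impossible.
\end{proof}

\begin{remark}
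Modularity in Chow groups predicts rational equivalences $Z_+ \sim Z_-$ between distinct effective sums of special cycles. By Corollary \ref{cor:rigid}, a family of effective cycles joining $Z_+ + Y$ to $Z_- + Y$ can exist only if $Y$ has a non-special component.
\end{remark}

From now on we take $m = 1$, so that $d = (p-1)q$. For $x \in V$ with $(x,x)$ totally positive, write $\mc{D}(x) = \mc{D}(\C x)$ and $Z(x) = Z(\C x)$.

\begin{corollary}\label{cor:polyhedral}
The pseudo-effective classes of codimension $q$ and defect zero form a face $\mc{K}$ of the pseudo-effective cone. It is generated by finitely many special cycles, and $c_q(\mc{E})$ lies in its relative interior.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:main}, the set $\mc{K}$ is a face, and it is the closed convex cone generated by $\gamma$ and the $Z(x)$. Normalize these generators to have degree one.

We first show that any sequence of distinct normalized special cycles tends to the normalized $\gamma$. Fix a positive line $U_1$. The cycles are the images of closed $G_{U_1}$-orbits in $\Gamma \backslash G$. By the Mozes--Shah theorem \cite{MS95}, any limit of their invariant probability measures is the invariant measure on a closed orbit of a connected group $L \supseteq G_{U_1}$. Moreover, along the subsequence, the orbits eventually lie in right translates of that orbit by elements $g_i \to 1$. If $L \neq G$, then $L$ preserves $U_1$ by Lemma \ref{lem:subgroups}. The inclusion $g_i G_{U_1} g_i^{-1} \subseteq L$ then forces $g_i U_1 = U_1$, so the cycles eventually coincide. Hence $L = G$, and the claim follows from \eqref{eq:segre}.

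Next, let $\beta$ be a linear functional on $H^{2q}(X,\R)$ which is non-negative on $\mc{K}$ and vanishes on $\gamma$. Let $\varphi$ be a $\Gamma$-invariant Schwartz function on the finite adelic points of $V$. By Kudla--Millson \cite{KM90}, the series
\[
f_\varphi(\tau) = (-1)^q \varphi(0) \beta(\gamma) + \sum_{\substack{x \in \Gamma \backslash V \\ (x,x) \gg 0}} \varphi(x) \, \beta(Z(x)) \, e^{2 \pi i \operatorname{tr}((x,x) \tau)}
\]
is a holomorphic Hilbert modular form of weight $n$. Its translates under $\SL_2(F_0)$ are series of the same shape, for other $\varphi$. All constant terms vanish, so $f_\varphi$ is cuspidal, and $f_\varphi(iy, \ldots, iy) \to 0$ as $y \to 0$. For $\varphi \geq 0$ the Fourier coefficients are non-negative, so they all vanish. Thus $\beta = 0$ on $\mc{K}$, which means that $\gamma$ is in the relative interior.

A neighborhood of the normalized $\gamma$ in the degree-one slice of $\mc{K}$ contains all but finitely many normalized special cycles. So the slice has finitely many extreme points, each given by a special cycle.
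\end{proof}

\section{Positive forms whose classes are not pseudo-effective}

\subsection{Statement}
Fix a neat congruence subgroup $\Gamma_0$, with quotient $X_0$. Fix a $\Gamma_0$-stable $\mc{O}_F$-lattice $\Lambda \subseteq V$ on which the pairing is integral. Let $\mathfrak{l}$ be a prime of $F_0$ which splits in $F$, of large norm $\ell$. Then $\Lambda$ is self-dual at $\mathfrak{l}$, and the level of $\Gamma_0$ at $\mathfrak{l}$ is $\SL_n(\mc{O}_{F_0,\mathfrak{l}})$. Set
\[
\overline{G} = \SL_n(\F_\ell), \qquad \Gamma = \ker(\Gamma_0 \to \overline{G}), \qquad X = \Gamma \backslash \mc{D}.
\]
By strong approximation, $X \to X_0$ is a Galois \'etale cover with group $\overline{G}$.

\begin{theorem}\label{thm:positive}
If $\ell$ is sufficiently large, there is a $\Q$-linear combination of special cycles $Z(x)$, $c_q(\mc{E})$ and $c_1(\mc{E})^q$ on $X$ whose class is not pseudo-effective and has strictly strongly positive harmonic representative.
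\end{theorem}

We will find a harmonic form in the span of the special cycles whose periods over all special cycles are very small, and add a multiple of it to $\gamma$. Below, $c, C > 0$ denote constants depending only on $\Gamma_0$ and $\Lambda$, which may change from line to line.

\subsection{Stabilizers of special cycles}
We have $\Lambda/\mathfrak{l}\Lambda = \F_\ell^n \oplus (\F_\ell^n)^\vee$, and the Hermitian norm of $\bar x = (x_1,x_2)$ is $x_2(x_1)$. Call $\bar x$ \emph{primitive} if $x_1$ and $x_2$ are both nonzero. The group $\overline{G}$ acts transitively on the primitive vectors of a given norm. Counting these vectors, we see that the stabilizer $B_{\bar x} \subseteq \overline{G}$ satisfies
\begin{equation}\label{eq:index}
\tfrac12 \ell^{2n-1} \leq [\overline{G} : B_{\bar x}] \leq \ell^{2n-1}.
\end{equation}
After scaling by $F^\times$, any nonzero $x \in V$ is integral at $\mathfrak{l}$ with primitive reduction $\bar x$.

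\begin{lemma}\label{lem:stabilizer}
If $(x,x)$ is totally positive and $\bar x$ is primitive, then the stabilizer of $Z(x) \subseteq X$ in $\overline{G}$ is $B_{\bar x}$.
\end{lemma}
\begin{proof}
An element of $\Gamma_0$ preserving $Fx$ acts on it by a root of unity, hence trivially by neatness. So the stabilizer of $Z(x)$ is the image of $\Gamma_0 \cap \SU(x^\perp)$. The space $x^\perp$ has signature $(p-1,q)$, so strong approximation applies to $\SU(x^\perp)$. The image is therefore the reduction of the stabilizer of $x$ in $\SL_n(\mc{O}_{F_0,\mathfrak{l}})$.

This reduction is all of $B_{\bar x}$, because the orbit map from $\SL_n$ to the smooth scheme of primitive vectors of norm $(x,x)$ is smooth. Indeed, for $n \geq 3$, its differential $A \mapsto (Ax_1, -x_2A)$ maps $\mathfrak{sl}_n(\F_\ell)$ onto $\{(y_1,y_2) : x_2(y_1) + y_2(x_1) = 0\}$.
\end{proof}

\subsection{Independence of special cycles}
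Set $e_0 = [F_0 : \Q]$ and $t = \ell^{1/(4ne_0)}$.

\begin{lemma}\label{lem:dimension}
For large $\ell$, the special cycles span a subspace of $H^{2q}(X,\R)$ of dimension at least $c \, t^{1/2} \ell^{2n-1}$.
\end{lemma}
\begin{proof}
Call $x \in \Lambda$ \emph{short} if $0 < (x,x) \leq t$ at every real place. Then $(x,x)$ is prime to $\mathfrak{l}$, so $\bar x$ is primitive. Let $\mc{Z}$ be the finite set of subvarieties $Z(x) \subseteq X$ with $x$ short. We bound $|\mc{Z}|$ from below, and then show that an intersection matrix indexed by $\mc{Z}$ has rank at least $|\mc{Z}|/2$.

\emph{Step 1: the size of $\mc{Z}$.} Since $p \geq 2$, we can fix orthogonal vectors $x', x'' \in \Lambda$ with totally positive norms. The vectors $x_a = x' + a x''$ are short for integers $1 \leq a \leq c t^{1/2}$. We have $\Lambda \cap F x_a = \mathfrak{a}^{-1} x_a$ for an integral ideal $\mathfrak{a}$ dividing $(x',x')$. The number $N_{F_0/\Q}((x_a,x_a))/N\mathfrak{a}$ depends only on the $\Gamma_0$-orbit of the line $F x_a$. Its numerator strictly increases with $a$, and its denominator takes boundedly many values. So these lines meet at least $c t^{1/2}$ orbits. Lemma \ref{lem:stabilizer} and \eqref{eq:index} give
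\[
|\mc{Z}| \geq c \, t^{1/2} \ell^{2n-1}.
\]

\emph{Step 2: intersections.} Suppose $x, y$ are short and linearly independent, and that $\mc{D}(x)$ meets $\mc{D}(y)$. Then the intersection is transverse, and $x,y$ span a totally positive plane. Their Gram determinant is a nonzero element of $\mc{O}_{F_0}$ of norm at most $t^{2e_0} < \ell$, so it is prime to $\mathfrak{l}$. Hence $\bar y$ has a nonzero component in $\bar x^\perp$. This has two consequences.
\begin{itemize}
\item We have $y \notin \Gamma x$. So each $Z \in \mc{Z}$ is smooth, with normal bundle $\mc{E}^\vee$.
\item The group $B_{\bar x} \cong \SL_{n-1}(\F_\ell)$ acts on $\bar x^\perp$ by the sum of the standard representation and its dual. So the $B_{\bar x}$-orbit of $\bar y$ has at least $\ell$ elements. By Lemma \ref{lem:stabilizer}, so does that of $Z(y)$.
\end{itemize}
For $Z, Z' \in \mc{Z}$, define
\[
I(Z,Z') = Z \cdot Z' \cdot \gamma^{p-2}, \qquad v(Z) = Z \cdot \gamma^{p-1}.
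\]
The number $v(Z)$ is a fixed positive multiple of $\deg Z$. We have $I(Z,Z) = (-1)^q v(Z)$, and $I(Z,Z') \geq 0$ for $Z \neq Z'$.

\emph{Step 3: row sums.} The cycle $\sum_{Z \in \mc{Z}} Z$ is pulled back from $X_0$. If $x$ is short and $\mc{D}(x)$ meets a fixed compact set, then $x$ has length $O(t^{1/2})$ in the Euclidean space $\Lambda \otimes \R$ of dimension $2ne_0$. So the cycle on $X_0$ has degree $O(t^{ne_0}) = O(\ell^{1/4})$. Its harmonic representative therefore has sup-norm $O(\ell^{1/4})$. Integrating this representative against $\gamma^{p-2}$ over $Z$ gives
\begin{equation}\label{eq:row}
\sum_{Z' \neq Z} I(Z,Z') \leq C \ell^{1/4} v(Z).
\end{equation}
By Step 2, each nonzero term of this sum is repeated at least $\ell$ times. Hence
\begin{equation}\label{eq:entry}
I(Z,Z') \leq C \ell^{-3/4} \min(v(Z), v(Z')) \qquad (Z \neq Z').
\end{equation}

\emph{Step 4: the rank.} The symmetric matrix $\bigl(I(Z,Z')/\sqrt{v(Z)v(Z')}\bigr)$ equals $(-1)^q \,\mathrm{Id} + A$, where $A$ has zero diagonal. By \eqref{eq:row} and \eqref{eq:entry},
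\[
\operatorname{tr} A^2 = \sum_Z \sum_{Z' \neq Z} \frac{I(Z,Z')}{v(Z)} \cdot \frac{I(Z,Z')}{v(Z')} \leq C \ell^{-1/2} |\mc{Z}|.
\]
The kernel of $(-1)^q\,\mathrm{Id} + A$ has dimension at most $\operatorname{tr} A^2$. So the rank is at least $|\mc{Z}|/2$ for large $\ell$.
\end{proof}

\subsection{A random harmonic form}
We normalize the $L^2$ product on $X$ using the probability measure. Consider the real harmonic forms whose classes lie in the span of $\gamma$ and the special cycles. Let $\mc{H}$ be the orthogonal complement of $\gamma$ in this space. It is stable under $\overline{G}$, and Lemma \ref{lem:dimension} gives
\begin{equation}\label{eq:N}
N := \dim \mc{H} \geq c \, t^{1/2} \ell^{2n-1}.
\end{equation}
For a form $\psi$ and a subgroup $B \subseteq \overline{G}$, let $\psi_B$ be the average of $\psi$ over $B$.

\begin{lemma}\label{lem:random}
For large $\ell$, there is a form $\xi \in \mc{H}$ with
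\[
\|\xi\|_2^2 \geq \tfrac12, \qquad \|\xi\|_\infty \leq C \sqrt{\log \ell}, \qquad \|\xi_{B_{\bar x}}\|_\infty \leq C t^{-1/4} \sqrt{\log \ell} \quad \text{for all primitive } \bar x.
\]
\end{lemma}
\begin{proof}
Let $\Omega(y) \subseteq X$ be the ball around $y$ of a fixed radius, smaller than the injectivity radius of $X_0$. Its $\overline{G}$-translates are disjoint. Elliptic regularity on the homogeneous space $\mc{D}$ and H\"older's inequality give
\begin{equation}\label{eq:meanvalue}
|\psi(y)|^r \leq C^r \int_{\Omega(y)} |\psi|^r
\end{equation}
for harmonic forms $\psi$ and all $r \geq 1$.

Let $\xi_1, \ldots, \xi_N$ be an orthonormal basis of $\mc{H}$. Set $\xi = N^{-1/2} \sum g_i \xi_i$, where the $g_i$ are independent standard Gaussian variables. The variance $\mathbb{E}|\xi(y)|^2 = N^{-1} \sum |\xi_i(y)|^2$ is $\overline{G}$-invariant with mean one. So its integral over $\Omega(y)$ is at most $\vol(X_0)$, and \eqref{eq:meanvalue} gives
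\[
\mathbb{E}|\xi(y)|^2 \leq C.
\]

Let $B = B_{\bar x}$. For $\psi \in \mc{H}$, the form $\psi_B$ is harmonic and $B$-invariant. Hence
\[
|\psi_B(y)|^2 \leq C \int_{\Omega(y)} |\psi_B|^2 \leq \frac{C \vol(X)}{|B|} \|\psi\|_2^2 \leq C \ell^{2n-1} \|\psi\|_2^2.
\]
This bounds the operator norm of the linear map $\psi \mapsto \psi_B(y)$. Its target has bounded dimension, so the same bound holds for its Hilbert--Schmidt norm. With \eqref{eq:N}, we obtain
\[
\mathbb{E}|\xi_B(y)|^2 \leq C \ell^{2n-1}/N \leq C t^{-1/2}.
\]

If $\psi$ is a centered Gaussian harmonic form with variance at most $s^2$ at every point, then \eqref{eq:meanvalue} gives
\[
\mathbb{E} \|\psi\|_\infty^r \leq C^r \, \mathbb{E} \int_X |\psi|^r \leq \vol(X) (C s \sqrt{r})^r.
\]
We have $\vol(X) \leq C \ell^{n^2}$, and there are at most $\ell^{2n}$ groups $B_{\bar x}$. Take $r = \log \ell$ and apply Markov's inequality. For a suitable constant $C$, all the sup-norm bounds in the lemma hold simultaneously with probability at least $1/2$. Finally $\|\xi\|_2^2 = N^{-1} \sum g_i^2$ exceeds $1/2$ with probability tending to one.
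\end{proof}

\subsection{Proof of Theorem \ref{thm:positive}}
The subbundle $\mc{W}_1$ is $G$-invariant, hence parallel. By a theorem of Chern \cite{Che57}, the Laplacian commutes with orthogonal projection onto a parallel subbundle of forms. The currents $\gamma$ and $\delta_{Z(x)}$ take values in $\mc{W}_1$, so all forms in $\mc{H}$ do as well.

By \eqref{eq:segre}, the form $\gamma$ is a positive average of all the generators of $\mc{C}_1$. So it lies in the interior of $\mc{C}_1$ relative to $\mc{W}_1$, uniformly on $\mc{D}$. Take $\xi$ from Lemma \ref{lem:random}, and set
\[
\theta = \gamma + s \xi, \qquad s = c/\sqrt{\log \ell}.
\]
For $c$ small, the closed form $\theta$ takes values in $\mc{C}_1$. Thus it is strongly positive, and $\dfc(\theta) = 0$. Also $\deg \theta \leq C \vol(X)$.

Suppose the class of $\theta$ is pseudo-effective. Theorem \ref{thm:main} and Lemma \ref{lem:periodic} then give
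\[
[\theta] = a_0 [\gamma] + \sum_Z a_Z [Z], \qquad a_0, a_Z \geq 0, \qquad \sum_Z a_Z \deg Z \leq C \vol(X),
\]
where $Z$ runs over special cycles. By Lemma \ref{lem:stabilizer}, each $Z$ is stable under some $B = B_{\bar x}$. Hence
\[
\Bigl| \int_Z *\xi \Bigr| = \Bigl| \int_Z *\xi_B \Bigr| \leq C t^{-1/4} \sqrt{\log \ell} \, \deg Z.
\]
Pair $[\theta]$ with the closed form $*\xi$, and recall that $\xi$ is orthogonal to $\gamma$. We find
\[
\frac{c}{2 \sqrt{\log \ell}} \leq s \|\xi\|_2^2 = \frac{1}{\vol(X)} \int_X \theta \wedge *\xi \leq C t^{-1/4} \sqrt{\log \ell}.
\]
This is false for large $\ell$, since $t$ is a fixed positive power of $\ell$. So $[\theta]$ is not pseudo-effective.

The pseudo-effective cone is closed. Hence for small $\epsilon > 0$, the harmonic form $\theta + \epsilon \omega^q$ is strictly strongly positive, and its class is not pseudo-effective. Both conditions are open. This class is a finite real combination of special cycles, $c_q(\mc{E})$ and $c_1(\mc{E})^q$, so we may perturb the coefficients to be rational. \qed

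\begin{remark}
Products give such classes in every dimension $D$ and codimension $r$ with $2 \leq r \leq D-2$. Let $\alpha$ be the class just constructed for $p = q = 2$, and consider $\alpha \times [\mathbb{P}^{D-r-2}] \times [\mathrm{pt}]$ on $X \times \mathbb{P}^{D-r-2} \times \mathbb{P}^{r-2}$. It is not pseudo-effective, since cutting with hyperplanes from the middle factor and pushing forward recovers $\alpha$. Now add a small multiple of the $r$-th power of an ample class.
\end{remark}

\end{document}
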